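\documentclass[11pt,a4paper,twoside,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sd}{\mathbb{S}^2}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The Bernstein problem for complete multigraphs]
{The Bernstein problem for complete multigraphs and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53A10, 53C42, 30C65, 35J93}
\keywords{Bernstein problem, multigraph, quasiconformal Gauss map,
minimal hypersurface, curvature estimates}

\begin{abstract}
We prove that a complete surface in $\R^3$ with quasiconformal Gauss map is a
plane if its Gauss image lies in a closed hemisphere. Nothing is assumed about
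the size of the dilatation, the curvature or the area growth. The same method
shows that a complete minimal hypersurface of $\R^8$ whose Gauss image lies in an
open hemisphere is a hyperplane, and this dimension is optimal. Among the
applications is a curvature estimate for $H$-hypersurfaces transverse to a unit
Killing field in manifolds of dimension at most $8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma\looparrowright\R^{n+1}$, $n\geq2$, be a connected immersed
hypersurface with a global unit normal $N$ and second fundamental form $A$. We
write $\pi$ for the projection onto $\R^n$, $h$ for the last coordinate, and
$\nu=\langle N,e_{n+1}\rangle$. When $\nu>0$ we call $\Sigma$ a
\emph{multigraph}. Distances $d$ and balls $B(p,r)$ are intrinsic.

Given $K\geq1$ and $L\geq0$, a $C^2$ surface in $\R^3$ is called
$(K,L)$-\emph{quasiminimal} if its principal curvatures satisfy
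\begin{equation}\label{E.qm}
\kappa_1^2+\kappa_2^2\leq-(K+K^{-1})\,\kappa_1\kappa_2+L^2 .
\end{equation}
For $L=0$ we say $K$-\emph{quasiminimal}. This means that the Gauss map is
orientation reversing and $K$-quasiconformal, branch points being allowed.
Minimal surfaces correspond to $K=1$.

Bernstein's theorem on entire minimal graphs has two classical extensions. In
1977, Simon \cite{Simon} proved it for entire quasiminimal graphs in $\R^3$. In
1968, Simons \cite{Simons} proved it for entire minimal graphs in $\R^{n+1}$,
$n\leq7$. Both proofs use the area bound which comes from being a graph. A
complete multigraph may have infinitely many sheets, and it has no such bound a
priori.

For minimal surfaces in $\R^3$ this makes no difference, since Osserman
\cite{Oss} showed in 1959 that the Gauss image of a complete non-flat minimal
surface is dense. Whether the same holds for quasiminimal surfaces is a question
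that goes back to \cite[Section 5]{Simon}; see also \cite{FGM}. The case of a
hemisphere has been studied under additional hypotheses. In 1991, Hoy \cite{Hoy}
treated it for $K<3$. More recently Fern\'andez, G\'alvez and Mira \cite{FGM}
treated it for any $K$, provided that the second fundamental form is bounded.
Alarc\'on and L\'opez \cite{AL} obtained related results for harmonic immersions.

In higher dimensions, the Gauss map theorems of Solomon \cite{Sol} and of Jost,
Xin and Yang \cite{JXY} assume area minimization or control of the volume growth.
Minimal multigraphs are stable, so in $\R^{n+1}$, $n\leq6$, complete ones are
flat by the stable Bernstein theorem. The last case of that theorem was obtained
in 2026 by Hong, Li and Wang \cite{HLW}. This argument stops short of $\R^8$,
which contains complete non-flat stable minimal hypersurfaces.

In this paper we solve the Bernstein problem for complete multigraphs in both
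settings.

\medskip

\noindent{\bf Main Theorem.} {\em
\begin{enumerate}
\item For every $K\geq1$ there exists $\varepsilon=\varepsilon(K)>0$ such that
any complete $K$-quasiminimal surface in $\R^3$ with $\nu\geq-\varepsilon$ is a
plane.
\item If $n\leq7$, any complete minimal hypersurface in $\R^{n+1}$ with $\nu>0$
is a hyperplane.
\end{enumerate}}

\medskip

Both statements have local versions, Theorems \ref{T.local} and \ref{T.killing}.
The method comes from the blow-up argument of Rosenberg, Souam and Toubiana
\cite{RST}, which needs only $C^{1,\alpha}$ control, and from their observation
that a limit of graphs is vertical as soon as it is vertical at one point. Let us
describe the steps.

A counterexample is first replaced, through a blow-up, by a complete non-flat
multigraph $S$ with bounded local geometry. In (1) the curvature is not under
control, so we rescale by the radius on which the normal turns by a fixed amount,
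and $S$ is only of class $C^{1,\alpha}$. Next we show that $S$ is almost flat
wherever it is almost vertical. In (1) this follows from the Schwarz lemma, and
in (2) from the stable Bernstein theorem in one dimension less. The central step
is that a complete $C^1$ multigraph with this property, and with a Harnack
inequality for $\nu$, is a graph over a convex domain. This step holds in every
dimension and uses no differential equation. The area bounds for graphs then
become available, and they force $S$ to be flat.

The continuation of a graph along a vertical asymptote is an idea of Hauswirth,
Rosenberg and Spruck \cite{HRS}. It was adapted to quasiminimal surfaces of
bounded curvature in \cite{FGM}, where the blow-up of \cite{RST} is also applied
to Weingarten surfaces. Rescaling by a graphical radius is a familiar device, see
White \cite{White}.

\medskip

Statement (2) is false for $n\geq8$, by the entire graphs of Bombieri, De Giorgi
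and Giusti \cite{BDG}. For $n=7$ its proof relies on the preprint \cite{HLW}.
Statement (1) does not use that work. We make no claim about Simon's question when
the omitted set is small and $K$ is large; for $K$ near $1$ see Theorem
\ref{T.five}.

\begin{cor}
The Gauss image of a complete non-planar quasiminimal surface in $\R^3$ meets
every open hemisphere. If $n\leq7$, a complete minimal hypersurface of $\R^{n+1}$
whose Gauss image lies in a closed hemisphere is a cylinder $\Sigma'\times\R$
over a complete minimal hypersurface $\Sigma'$ of $\R^n$.
\end{cor}

\begin{proof}
The first assertion is (1), after a rotation. For the second we may assume
$\nu\geq0$. Since $\Delta\nu=-|A|^2\nu$, either $\nu\equiv0$ or $\nu>0$. In the
first case $e_{n+1}$ is tangent to $\Sigma$, and its flow splits off a line. In
the second case $\Sigma$ is a hyperplane by (2).
\end{proof}

\section{Proof of the Main Theorem}

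Inequality \eqref{E.qm} provides no Schauder estimates. For instance, if $1<a<2$,
the graph of $r^a\cos2\theta$ over the unit disk is of class $C^1\cap W^{2,2}$,
is quasiminimal away from the origin, and has unbounded curvature. For this
reason we carry out the geometric part of the proof for $C^1$ hypersurfaces.

We will use the following elementary fact, obtained by lifting radial segments.

\begin{lem}\label{L.graph}
Let $\Sigma$ be a $C^1$ hypersurface and $e$ a unit vector. Suppose that $B(P,r)$
has compact closure and that $|N-e|\leq1/10$ on it. Then a neighborhood of $P$ in
$B(P,r)$ is the graph of a function with gradient at most $1/5$, defined on the
disk of radius $r/2$ in $e^\perp$ centered at the projection of $P$. This
neighborhood contains $B(P,r/2)$.
\end{lem}

\begin{defn}
A complete $C^1$ multigraph is \emph{vertically flat} if:
\begin{enumerate}
\item[(F1)] there is $C_0$ such that $\nu(Q)\leq C_0\,\nu(P)$ whenever
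$d(P,Q)\leq10$;
\item[(F2)] $\osc_{B(P,10)}N\to0$ as $\nu(P)\to0$.
\end{enumerate}
\end{defn}

On a multigraph $\pi$ is a local diffeomorphism and $|d\pi(w)|\geq\nu|w|$. The
next lemma describes the only way in which a segment can fail to lift.

\begin{lem}\label{L.wall}
Let $S$ be vertically flat. Let $\sigma:[0,1]\to\R^n$ be a segment ending at $q$,
and let $\gamma:[0,1)\to S$ be a lift of $\sigma$ which does not extend to $t=1$.
Then there are a ball $D\subset\R^n$ centered at $q$, a non-constant affine
function $\ell$ with $\ell(q)=0$, and an open set $U\subset S$ such that:
\begin{enumerate}
\item $\gamma(t)\in U$ for $t$ close to $1$;
\item $\pi$ maps $U$ homeomorphically onto $D\cap\{\ell>0\}$;
\item as $\ell\circ\pi\to0$ in $U$, we have $|h|\to\infty$, and $N$ tends to a
horizontal unit normal of $\{\ell=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
By (F1) and completeness, every path of length less than $10\,\nu(P)/C_0$ issued
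from $\pi(P)$ has a lift issued from $P$. Hence $\nu(\gamma(t))\to0$ as $t\to1$.

Let $\eta>0$ be small. Below, $C$ depends only on $n$ and $C_0$. Choose $t_0$ so
that, for $t\geq t_0$,
\[
\nu(\gamma(t))\leq\eta,\qquad \osc_{B(\gamma(t),10)}N\leq\eta,\qquad
|\sigma(t)-q|\leq\eta .
\]
Take orthonormal coordinates $(x,y)\in\R^{n-1}\times\R$ centered at $q$, with
$e_y$ in the direction of the horizontal part of $N(\gamma(t_0))$. Let $z$ be the
vertical coordinate and $z_0=h(\gamma(t_0))$.

Let $I\ni z_0$ be the largest open interval such that a neighborhood $G$ of
$\gamma(t_0)$ in $S$ is a graph $y=v(x,z)$ over $\{|x|<2\}\times I$ with
$|Dv|\leq1/5$. It exists by Lemma \ref{L.graph}. On $G$ we have
\[
v_z=-\nu\sqrt{1+|Dv|^2}<0 ,
\]
so (F1) gives
\begin{equation}\label{E.harnack}
|v_z(x,z)|\leq C\,|v_z(0,z)|\qquad\text{for }|x|<2,\ z\in I .
\end{equation}

\medskip
\noindent{\bf Claim:} if $t\geq t_0$, $\gamma(t)\in G$ and $z=h(\gamma(t))$, then
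$|v(\cdot,z)|\leq C\eta$ and $(z-1,z+1)\subset I$.

Since $|\sigma(t)-q|\leq\eta$ and $|Dv|\leq1/5$, we have $|v(0,z)|\leq2\eta$.
Likewise $|v(0,z_0)|\leq2\eta$. Moreover $|v(\cdot,z_0)|\leq C\eta$, because
$|N-e_y|\leq C\eta$ on $B(\gamma(t_0),10)$. As $v_z$ has constant sign,
integration of \eqref{E.harnack} between $z_0$ and $z$ yields
\[
|v(x,z)-v(x,z_0)|\leq C\,|v(0,z)-v(0,z_0)|\leq C\eta .
\]
This is the first assertion.

The slice of $G$ at height $z$ lies in $B(\gamma(t),10)$, so $D_xv(\cdot,z)$ has
oscillation at most $C\eta$. Together with the bound for $v(\cdot,z)$, this gives
$|D_xv(\cdot,z)|\leq C\eta$. Since also $\nu(\gamma(t))\leq\eta$, we obtain
$|N-e_y|\leq C\eta$ on $B(\gamma(t),10)$. We fix $\eta$ so that $C\eta\leq1/10$.
Lemma \ref{L.graph} now provides a graph through $\gamma(t)$ over
$\{|x|<2\}\times(z-1,z+1)$. It agrees with $G$ on their common domain, and the
claim follows from the maximality of $I$.

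\medskip

By the claim, $G$ contains $B(\gamma(t),1)$ whenever it contains $\gamma(t)$.
Therefore $\gamma([t_0,1))\subset G$. Along this curve $|x|\leq\eta$, the height
stays at distance at least $1$ from the ends of $I$, and $\nu\to0$. Since $\nu$
has a positive minimum on compact sets, $h(\gamma(t))$ tends to $+\infty$ or to
$-\infty$. The two cases are symmetric, and we treat the first.

Every $z\geq z_0$ is then the height of some $\gamma(t)$, and $t\to1$ as
$z\to\infty$. The functions $v(\cdot,z)$ are uniformly bounded and uniformly
Lipschitz, and they decrease to a function $v_\infty$. By (F2) the oscillation of
$D_xv(\cdot,z)$ tends to $0$. Hence $v_\infty$ is affine and $D_xv\to Dv_\infty$.
By (F1) we also have $v_z\to0$. Finally $v_\infty(0)=0$, because $\sigma(t)\to q$.

The part of $G$ where $z>z_0$ projects homeomorphically onto
\[
\{|x|<2,\ v_\infty(x)<y<v(x,z_0)\}.
\]
We take $\ell=y-v_\infty(x)$ and a ball $D\subset\{|x|<1,\ y<v(x,z_0)\}$ centered
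at $q$, and we let $U$ be the corresponding part of $G$.
\end{proof}

\begin{prop}\label{P.convex}
A vertically flat multigraph $S\looparrowright\R^{n+1}$ is the graph of a function
$u$ on a domain $\Omega$ which is $\R^n$, a half-space or a slab. At each point of
$\partial\Omega$ we have $|u|\to\infty$, and $N$ tends to a horizontal unit normal
of $\partial\Omega$. In particular $S$ is properly embedded.
\end{prop}

\begin{proof}
Fix $P_0\in S$ and put $a=\pi(P_0)$. Let $\Omega$ be the set of $x\in\R^n$ such
that $[a,x]$ has a lift issued from $P_0$, and let $s(x)$ be the endpoint of this
lift. Then $\Omega$ is open and star-shaped, $s$ is a continuous section of $\pi$,
and $s(\Omega)$ is open in $S$. We show that $s(\Omega)$ is also closed.

Let $P$ be in its closure, and let $s'$ be a section through $P$ over a small ball
centered at $\pi(P)$. This ball contains a point $b\in\Omega$ with $s(b)=s'(b)$.
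Along the segment from $b$ to $\pi(P)$, the two sections agree as long as the
segment remains in $\Omega$. So it suffices to exclude the existence of a first
point $c$ of this segment outside $\Omega$.

If $a,b,c$ are collinear, then $s|_{[a,b]}$ and $s'|_{[b,c]}$ together give a lift
of $[a,c]$, and $c\in\Omega$. Otherwise let $T$ be the closed triangle $abc$ with
the side $(a,c]$ removed. It is convex and contained in $\Omega$. The lift of
$[a,c]$ stops at some $q\in(a,c]$. Let $D,\ell,U$ be given by Lemma \ref{L.wall}.

Consider the set of $x\in T\cap D$ with $s(x)\in U$. It is open in $T\cap D$, and
it is non-empty by item (1) of the lemma. It is closed in $T\cap D$, because
$h\circ s$ is locally bounded on $\Omega$ while $|h|\to\infty$ on $U$ as
$\ell\to0$. Therefore $s(T\cap D)\subset U$, and $\ell>0$ on $T\cap D$.

\medskip
\noindent{\em Case 1:} $q\neq c$. Then $\ell\geq0$ on $[a,c]$ near its interior
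point $q$, and $\ell(q)=0$. So $\ell$ vanishes on $[a,c]$, contrary to items (1)
and (2) of the lemma.

\medskip
\noindent{\em Case 2:} $q=c$. As $x\to c$ along $[b,c)$, item (3) gives
$|h(s(x))|\to\infty$. But $s(x)=s'(x)\to s'(c)$, again a contradiction.

\medskip

Thus $S=s(\Omega)$ is a graph. Since $P_0$ was arbitrary, $\Omega=\pi(S)$ is
convex. If $q\in\partial\Omega$, Lemma \ref{L.wall} applies to $[a,q]$ and gives
$D\cap\{\ell>0\}\subset\Omega$. By convexity $\Omega\subset\{\ell>0\}$. So
$\partial\Omega$ is locally a hyperplane, and hence consists of at most two
parallel hyperplanes. The behavior of $u$ and $N$ at $\partial\Omega$ is item (3).
\end{proof}

\bigskip

We turn to statement (1). Call a $C^1$ surface \emph{weakly quasiminimal} if
$N\in W^{1,2}_{\rm loc}$ and, for some constant $c$,
\begin{equation}\label{E.weak}
|dN|^2\leq-c\,\det dN\qquad\text{almost everywhere},
\end{equation}
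where $dN$ is viewed as an endomorphism of the tangent plane. If part of such a
surface is the graph of a function $\varphi$ with bounded gradient, then
$\varphi\in W^{2,2}_{\rm loc}$, and \eqref{E.weak} is equivalent to
$|D^2\varphi|^2\leq-c'\det D^2\varphi$ for another constant $c'$.

We need Nirenberg's estimate \cite{Nir}, see \cite[Section 12.1]{GT}. Let
$\varphi$ be a $C^2$ function on a disk of radius $r$, with $|D\varphi|\leq1$ and
\begin{equation}\label{E.hess}
|D^2\varphi|^2\leq-K_1\det D^2\varphi+L_1^2 .
\end{equation}
Then, on the concentric disk of radius $r/2$,
\begin{equation}\label{E.nir}
\int|D^2\varphi|^2\leq C,\qquad
|D\varphi(x)-D\varphi(x')|\leq C\Big(\frac{|x-x'|}{r}\Big)^{\alpha},
\end{equation}
where $\alpha>0$ depends only on $K_1$, and $C$ only on $K_1$ and an upper bound
for $L_1r$. A graph with gradient at most $1/5$ in a $(K,L)$-quasiminimal surface
satisfies \eqref{E.hess} with $K_1=K_1(K)$ and $L_1\leq C(K)L$.

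Given a ball $B(p,R)$ with compact closure, we set, for $x\in B(p,R)$,
\[
\delta(x)=R-d(p,x),\qquad
\rho(x)=\sup\bigl\{r\leq\delta(x)\ :\ |N-N(x)|\leq\tfrac1{10}
\text{ on }B(x,r)\bigr\}.
\]

\begin{lem}\label{L.blowup}
Let $B(p_j,R_j)$ be balls with compact closure in $(K,L_j)$-quasiminimal surfaces.
Suppose that $L_jR_j\leq1$ and $\rho(p_j)/R_j\to0$. After suitable translations
and dilations, and with suitable base points, a subsequence converges to a complete
weakly quasiminimal surface $S$. The convergence is in $C^1$ on compact sets, with
local $W^{2,2}$ bounds. The normal of $S$ is uniformly continuous and
non-constant, and $|N-N(P)|\leq1/10$ on $B(P,1/2)$ for every $P\in S$.
\end{lem}

\begin{proof}
Since $N$ is uniformly continuous on the ball, $M_j=\sup\delta/\rho$ is finite. By
hypothesis $M_j\to\infty$. Choose $x_j$ with $\delta(x_j)/\rho(x_j)\geq2M_j/3$,
move it to the origin, and dilate so that $\rho(x_j)=1$. Then
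$\delta(x_j)\to\infty$, and the rescaled constants $L_j$ tend to $0$. On
$B(x_j,\delta(x_j)/4)$ we have
\[
\rho\geq\frac{\delta}{M_j}\geq\frac{3\,\delta(x_j)}{4M_j}\geq\frac12 .
\]
Also, as $\rho(x_j)=1<\delta(x_j)$, there is a point at distance at most $1$ from
$x_j$ where $|N-N(x_j)|=1/10$.

By Lemma \ref{L.graph}, each point of $B(x_j,\delta(x_j)/4)$ is the center of a
graph of radius $1/4$ over its tangent plane, and \eqref{E.nir} holds uniformly
for these graphs. By induction on the radius, a ball of fixed radius about $x_j$
is covered by a bounded number of the corresponding half-size graphs. We extract
$C^1$ limits of these graphs and glue them by a diagonal argument, as in
\cite[Section 2]{RST}. This gives a complete connected surface $S$ whose normal
has the stated properties.

In each graph $D\varphi_j\to D\varphi$ uniformly and weakly in $W^{1,2}$. Hence
$\det D^2\varphi_j\to\det D^2\varphi$ as distributions. By lower semicontinuity,
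\eqref{E.hess} passes to the limit with $L_1=0$.
\end{proof}

\begin{prop}\label{P.weak}
No surface $S$ with the properties listed in Lemma \ref{L.blowup} satisfies
$\nu\geq0$.
\end{prop}

\begin{proof}
Suppose that $\nu\geq0$. In each graph of radius $1/4$, the Gauss map followed by
stereographic projection and a reflection is quasiregular, with uniformly bounded
dilatation. It is therefore a holomorphic function composed with a quasiconformal
homeomorphism of the disk \cite[Section 5.5]{AIM}. Since $N$ is not constant, it
is an open map, and so $\nu>0$.

Give the open upper hemisphere its hyperbolic metric $\nu^{-2}g_{\sd}$. The same
factorization and the Schwarz--Pick lemma bound the hyperbolic distance from
$N(P)$ to $N(Q)$ when $d(P,Q)\leq1/8$. Hence this distance is at most a constant
$C$ when $d(P,Q)\leq10$. Along a path of hyperbolic length at most $C$, the
function $\log\nu$ varies by at most $C$. Thus
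\[
\nu(Q)\leq e^C\nu(P),\qquad |N(Q)-N(P)|\leq Ce^C\nu(P)
\qquad\text{if }d(P,Q)\leq10 .
\]
So $S$ is vertically flat. By Proposition \ref{P.convex} it is the graph of a
function $u$ on a plane, a half-plane or a strip $\Omega$.

If $\Omega=\R^2$, then $S$ is a plane by Proposition \ref{P.entire} in the
appendix. This is a contradiction.

Otherwise we may assume that $\Omega=\{0<y<b\}$ with $b\leq\infty$ and, after a
reflection, that $u\to+\infty$ along $y=0$. Since $N$ is uniformly continuous, from
any point of $S$ where $N$ is at distance at least $1/10$ from $\pm e_y$ one can
move in $S$ so as to lower $y$ by a fixed amount. As $y>0$ on $S$, there is
$y_0\in(0,b)$ such that $N$ is within $1/10$ of $\pm e_y$ wherever $y\leq y_0$.

It follows that $u(x,\cdot)$ decreases strictly from $+\infty$ to $u(x,y_0)$ on
$(0,y_0]$. So this part of $S$ is a graph $y=v(x,z)$ with bounded gradient over
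$G=\{z>u(x,y_0)\}$, where $0<v<y_0$ in $G$ and $v=y_0$ on $\partial G$. This
contradicts Proposition \ref{P.barrier}.
\end{proof}

We can now prove a local form of statement (1).

\begin{thm}\label{T.local}
For every $K\geq1$ there exist $\varepsilon,\alpha,C>0$ with the following
property. Let $B(p,R)$ be a ball with compact closure in a $(K,L)$-quasiminimal
surface. Assume that $LR\leq1$ and that $\nu\geq-\varepsilon$ on the ball. Then
\[
|N(q)-N(p)|\leq C\Big(\frac{d(p,q)}{R}\Big)^{\alpha}
\qquad\text{for all }q\in B(p,R).
\]
\end{thm}

\begin{proof}
There are $\varepsilon,c>0$ such that the hypotheses imply $\rho(p)\geq cR$.
Otherwise we would have a sequence with $\nu\geq-1/j$ and $\rho(p_j)\leq R_j/j$,
and Lemma \ref{L.blowup} would give a surface excluded by Proposition
\ref{P.weak}.

For $d(p,q)\leq cR/4$, the estimate is \eqref{E.nir} applied to the graph of
radius $cR/2$ centered at $p$. For the other points it follows from
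$|N(q)-N(p)|\leq2$.
\end{proof}

Taking $L=0$ and letting $R\to\infty$, we see that $N$ is constant on a complete
$K$-quasiminimal surface with $\nu\geq-\varepsilon$. This proves (1).

\bigskip

For statement (2) we use the stable Bernstein theorem: {\em a complete, connected,
two-sided stable minimal hypersurface immersed in $\R^n$, $n\leq7$, is flat.} It
is due to do Carmo--Peng \cite{DP}, Fischer-Colbrie--Schoen \cite{FS} and
Pogorelov \cite{Pog} for $n=3$, to Chodosh--Li \cite{CL} for $n=4$, to
Chodosh--Li--Minter--Stryker \cite{CLMS} for $n=5$, to Mazet \cite{Maz} for $n=6$,
and to Hong--Li--Wang \cite{HLW} for $n=7$.

\begin{prop}\label{P.minimal}
Let $n\leq7$, and let $S\looparrowright\R^{n+1}$ be a complete minimal
hypersurface with $|A|$ bounded and $\nu\geq0$. If $S$ carries a positive Jacobi
function, then $S$ is a hyperplane.
\end{prop}

\begin{proof}
The positive Jacobi function makes $S$ stable \cite{FS}. Suppose first that $\nu$
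has a zero. Then $\nu\equiv0$ by the strong maximum principle, and $S=S'\times\R$
with $S'$ complete and minimal in $\R^n$. Test the stability inequality with
$f(x)\chi(z/R)$, where $f$ and $\chi$ have compact support, and let $R\to\infty$.
We find that $S'$ is stable, so $S$ is flat.

Now assume $\nu>0$. As $|A|$ is bounded, the Harnack inequality for
$\Delta\nu+|A|^2\nu=0$ gives (F1). To check (F2), let $\nu(P_j)\to0$ and translate
$P_j$ to the origin. A subsequence of the translates converges smoothly to a
complete minimal hypersurface with bounded curvature, on which $\nu\geq0$ and
$\nu(0)=0$. By the Harnack inequality, the functions $\nu/\nu(P_j)$ subconverge to
a positive Jacobi function on it. So the limit is flat by the first paragraph, and
(F2) follows.

By Proposition \ref{P.convex}, $S$ is a properly embedded graph over a domain
$\Omega$ bounded by at most two parallel hyperplanes. Extend $N$ to
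$\Omega\times\R$ by vertical translation, and to each component of the complement
by its constant boundary value. We obtain a continuous unit vector field on
$\R^{n+1}$ with zero distributional divergence. It calibrates $S$. Thus the region
$E$ below $S$ minimizes perimeter, and $E-te_{n+1}\subset E$ for all $t>0$.

We conclude by the argument of De Giorgi, using the regularity theory in
\cite{Giusti}. A blow-down of $E$ is a minimizing cone $E_\infty$ with the same
monotonicity. Since $n+1\leq8$, its boundary is smooth away from the origin, and
its link $\Gamma$ is a closed connected minimal hypersurface of the sphere. On
$\Gamma$ we have $\nu\geq0$ and $\Delta_\Gamma\nu+|A_\Gamma|^2\nu=0$.

If $\nu>0$ on $\Gamma$, integration gives $A_\Gamma=0$. If $\nu\equiv0$, the cone
is invariant under vertical translations, so it is smooth at the origin as well.
In both cases $E_\infty$ is a half-space. Hence $S$ has density $1$ at infinity,
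and it is a hyperplane by the monotonicity formula.
\end{proof}

Let now $\Sigma$ be as in (2), and suppose that $A(p)\neq0$. Let $x_j$ maximize
$|A(x)|\,(j-d(p,x))$ on $B(p,j)$. Move $x_j$ to the origin and dilate by
$|A(x_j)|$. The new hypersurfaces satisfy $|A(0)|=1$, and $|A|\leq2$ on balls of
radius $j|A(p)|/2$ about the base point. A subsequence converges to a complete
minimal hypersurface with $|A|\leq2$, $|A(0)|=1$ and $\nu\geq0$. It carries a
positive Jacobi function, obtained as a limit of $\nu/\nu(x_j)$. This contradicts
Proposition \ref{P.minimal} and completes the proof of the Main Theorem.
\qed

\section{Applications}

Our first application concerns $H$-hypersurfaces, that is, hypersurfaces of
constant mean curvature $H$. It covers the $H$-sections of Killing submersions
over bases of dimension at most $7$. We denote by $d(p,\partial\Sigma)$ the
supremum of the radii $r$ for which $B(p,r)$ has compact closure.

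\begin{thm}\label{T.killing}
For $n\leq7$ there is a constant $C=C(n)$ with the following property. Let
$(M^{n+1},g)$ be complete, with $|\sec|\leq\Lambda$, and let $\xi$ be a unit
Killing field on $M$. If $\Sigma\looparrowright M$ is an $H$-hypersurface
transverse to $\xi$, then
\[
|A(p)|\leq C\Big(|H|+\sqrt\Lambda+\frac1{d(p,\partial\Sigma)}\Big)
\qquad\text{for all }p\in\Sigma .
\]
\end{thm}

\begin{proof}
Orient $\Sigma$ so that $\nu=g(N,\xi)>0$. Then $\nu$ is a Jacobi function. The
Bochner formula for the unit Killing field gives
$|\nabla\xi|^2=\mathrm{Ric}(\xi,\xi)\leq n\Lambda$.

If the theorem fails, then after scaling there are examples with $\Lambda_j\leq1$,
$|H_j|\leq1$, $d(p_j,\partial\Sigma_j)\geq1$ and $|A(p_j)|\to\infty$. Let $x_j$
maximize $|A(x)|\,(\frac12-d(p_j,x))$ on $B(p_j,\frac12)$, and put
$\lambda_j=|A(x_j)|\to\infty$.

Pull back the metric, the field and the hypersurface by the exponential map at
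$x_j$. By \cite[Lemma 2.2]{RST}, the injectivity radius of the pulled-back metric
is at least $\pi/4$ near the origin. By \cite[Theorem 6]{HH} there is then a
harmonic chart of uniform size about the origin, in which the metric has uniform
$C^{1,\alpha}$ bounds. Both results hold in every dimension.

We dilate by $\lambda_j$ and make a linear change of coordinates. The metrics
converge to the Euclidean metric in $C^{1,\alpha}_{\rm loc}$. Their curvatures,
the mean curvatures, and the covariant derivatives of the normalized Killing
fields all tend to $0$. So these fields subconverge to a constant unit vector,
which we take to be $e_{n+1}$.

The hypersurfaces have $|A|=1$ at the origin and $|A|\leq2$ on balls whose radii
tend to infinity. As in \cite[Section 2]{RST}, the Schauder estimates for the mean
curvature equation give a subsequence converging in $C^2_{\rm loc}$ to a complete
minimal hypersurface $S\looparrowright\R^{n+1}$. It satisfies $|A|\leq2$,
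$|A(0)|=1$ and $\nu\geq0$. The potentials $|A|^2+\mathrm{Ric}(N,N)$ converge
locally uniformly to $|A|^2$. By the Harnack inequality and $W^{2,p}$ estimates,
the functions $\nu/\nu(x_j)$ subconverge to a positive Jacobi function on $S$.
This contradicts Proposition \ref{P.minimal}.
\end{proof}

\begin{rem}
The examples of \cite{BDG} show that Theorem \ref{T.killing} is false for
$n\geq8$. They also show that, for $n=7$, transversality cannot be weakened to
stability.
\end{rem}

The second application requires no bound on the derivatives of the mean curvature,
and no stability.

\begin{cor}
There are universal constants $\varepsilon,\alpha,C>0$ such that the following
holds. Let $\Sigma\looparrowright\R^3$ be a complete $C^2$ surface with
$|\kappa_1+\kappa_2|\leq L$ and $\nu\geq-\varepsilon$. Then
\[
|N(p)-N(q)|\leq C\,\bigl(L\,d(p,q)\bigr)^\alpha
\qquad\text{for all }p,q\in\Sigma .
\]
\end{cor}

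\begin{proof}
Since $\kappa_1^2+\kappa_2^2=-2\kappa_1\kappa_2+(\kappa_1+\kappa_2)^2$, the surface
is $(1,L)$-quasiminimal. For $L=0$ use the Main Theorem. For $L>0$ apply Theorem
\ref{T.local} with $R=1/L$; the estimate is trivial when $d(p,q)\geq R$.
\end{proof}

Finally, Fujimoto \cite{Fuj} proved that the Gauss map of a complete non-flat
minimal surface in $\R^3$ omits at most four points. This persists for small
dilatation in the following sense.

\begin{thm}\label{T.five}
Given five distinct points of $\sd$, there exists $K>1$ such that every complete
$K$-quasiminimal surface whose Gauss map omits them is a plane.
\end{thm}

\begin{proof}
Suppose that there are non-planar examples $\Sigma_j$ with $K_j\to1$, and fix
$p_j\in\Sigma_j$. By the Main Theorem, $|N-N(p_j)|$ exceeds $1/10$ somewhere on
$\Sigma_j$. So $\rho(p_j)/R_j\to0$ if the radii $R_j$ are large enough, and Lemma
\ref{L.blowup} provides a complete non-planar limit $S$.

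We have $(\kappa_1+\kappa_2)^2\leq(K_j+K_j^{-1}-2)\,|\kappa_1\kappa_2|$. By the
local $W^{2,2}$ bounds, the mean curvatures tend to $0$ in $L^2_{\rm loc}$. Hence
$S$ is locally a weak solution of the minimal surface equation, and it is a smooth
minimal surface. Its Gauss map has non-zero local degree at every point, so each
of its values is also taken on $\Sigma_j$ for large $j$. Therefore it omits the
five points, contrary to Fujimoto's theorem.
\end{proof}

\section{Appendix}

We prove here the two facts about functions of class $W^{2,2}_{\rm loc}$ used in
Proposition \ref{P.weak}. The first rests on a barrier of the kind introduced by
Miller \cite{Mil}.

\begin{prop}\label{P.barrier}
Let $G=\{(x,z):z>f(x)\}$, with $f:\R\to\R$ continuous. Let
$v\in C^0(\overline G)\cap W^{2,2}_{\rm loc}(G)$ be bounded, and suppose that
$|D^2v|^2\leq-c\det D^2v$ almost everywhere. If $v=y_0$ on $\partial G$, then
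$v\equiv y_0$.
\end{prop}

\begin{proof}
We may assume $c\geq2$. At almost every point, either $D^2v=0$, or its eigenvalues
have opposite signs and the ratio of their absolute values is at most $c$. Hence
$a^{ij}v_{ij}=0$ for a measurable symmetric matrix $(a^{ij})$ with eigenvalues in
$[1,c]$.

Use polar coordinates $(r,\theta)$ centered at $(0,f(0))$, with $|\theta|<\pi$ and
with the cut along the downward vertical ray. This ray meets $\overline G$ only at
its origin. Fix $\mu>2c$ and put
\[
\psi=r^\lambda\phi(\theta),\qquad \phi(\theta)=2e^{\mu\pi}-e^{\mu\theta}>0 .
\]
In the polar frame,
\[
r^{2-\lambda}D^2\psi=
\begin{pmatrix}
\lambda(\lambda-1)\phi&(\lambda-1)\phi'\\
(\lambda-1)\phi'&\phi''+\lambda\phi
\end{pmatrix}.
\]
We have $\phi''=\mu\phi'<0$. So for $\lambda=0$ the contraction of this matrix with
$(a^{ij})$ is at most $-(\mu-2c)|\phi'|$, which is bounded away from $0$. Therefore
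$a^{ij}\psi_{ij}\leq0$ for some small $\lambda>0$.

For any $t>0$, the functions $\pm(v-y_0)-t\psi$ are subsolutions, and they are
non-positive on $\partial G$ and near infinity. Alexandrov's maximum principle
\cite[Theorem 9.1]{GT} gives $|v-y_0|\leq t\psi$. We let $t\to0$.
\end{proof}

The second fact is Simon's theorem \cite{Simon}. We include a proof along his
lines to make clear that it holds with our regularity.

\begin{prop}\label{P.entire}
If the graph $S$ of $u\in C^1(\R^2)$ is weakly quasiminimal, then $u$ is affine.
\end{prop}

\begin{proof}
Put $W=\sqrt{1+|Du|^2}$ and $V=Du/W\in W^{1,2}_{\rm loc}$. The matrix $-DV$
represents $dN$ in the coordinates of $\R^2$. By \eqref{E.weak},
\[
\det DV\leq0\qquad\text{and}\qquad(\Div V)^2\leq2c\,|\det DV| .
\]
For smooth vector fields one has
$2\det DV=2\Div(V\Div V)-\partial_i\partial_j(V_iV_j)$. By approximation, for every
$\zeta\in C_0^\infty(\R^2)$,
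\[
2\int\zeta^2\det DV=-2\int(\Div V)\,V\cdot D(\zeta^2)-\int V_iV_j\,(\zeta^2)_{ij}.
\]
Take $\zeta=1$ on the disk of radius $r$, with support in the disk of radius $2r$,
$0\leq\zeta\leq1$, $|D\zeta|\leq C/r$ and $|D^2\zeta|\leq C/r^2$. Since $|V|\leq1$,
the Cauchy--Schwarz inequality gives $\int\zeta^2|\det DV|\leq C$, with $C$
independent of $r$. Thus $\Div V\in L^2(\R^2)$.

Let $\tau=\max\{-r,\min\{u,r\}\}$. Integrating by parts,
\[
\int_{\{|u|<r\}}\zeta\,\frac{|Du|^2}{W}
=-\int\tau\zeta\Div V-\int\tau\,V\cdot D\zeta\leq Cr^2 .
\]
Since $W\leq1+|Du|^2/W$, the part of $S$ in the Euclidean ball of radius $r$ about
the origin has area at most $Cr^2$.

On the closed upper hemisphere the area form equals $d\omega$ for a smooth $1$-form
$\omega$ with $|\omega|\leq1$. For a compactly supported Lipschitz function $f$ on
$S$, Stokes' theorem and \eqref{E.weak} give
\[
\int_Sf^2|dN|^2\leq c\,\Big|\int_Sd(f^2)\wedge N^*\omega\Big|
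\leq2c\int_S|f|\,|\nabla f|\,|dN| .
\]
Hence $\int_Sf^2|dN|^2\leq4c^2\int_S|\nabla f|^2$. By the quadratic area bound,
logarithmic cut-off functions make the right-hand side arbitrarily small. So $N$ is
constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} A. Alarc\'on \& F.J. L\'opez. {\em On harmonic quasiconformal
immersions of surfaces in $\R^3$}, Trans. Amer. Math. Soc. 365, 2013.

\bibitem{AIM} K. Astala, T. Iwaniec \& G. Martin. {\em Elliptic partial
differential equations and quasiconformal mappings in the plane}, Princeton
University Press, 2009.

\bibitem{BDG} E. Bombieri, E. De Giorgi \& E. Giusti. {\em Minimal cones and the
Bernstein problem}, Invent. Math. 7, 243--268, 1969.

\bibitem{DP} M. do Carmo \& C.K. Peng. {\em Stable complete minimal surfaces in
$\R^3$ are planes}, Bull. Amer. Math. Soc. 1, 903--906, 1979.

\bibitem{CL} O. Chodosh \& C. Li. {\em Stable minimal hypersurfaces in $\R^4$},
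Acta Math. 233, 2024.

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter \& D. Stryker. {\em Stable minimal
hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{FGM} I. Fern\'andez, J.A. G\'alvez \& P. Mira. {\em Quasiconformal Gauss
maps and the Bernstein problem for Weingarten multigraphs}, Amer. J. Math. 145,
2023; arXiv:2004.08275.

\bibitem{FS} D. Fischer-Colbrie \& R. Schoen. {\em The structure of complete stable
minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure
Appl. Math. 33, 199--211, 1980.

\bibitem{Fuj} H. Fujimoto. {\em On the number of exceptional values of the Gauss
maps of minimal surfaces}, J. Math. Soc. Japan 40, 235--247, 1988.

\bibitem{GT} D. Gilbarg \& N.S. Trudinger. {\em Elliptic partial differential
equations of second order}, Springer, 2001.

\bibitem{Giusti} E. Giusti. {\em Minimal surfaces and functions of bounded
variation}, Birkh\"auser, 1984.

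\bibitem{HRS} L. Hauswirth, H. Rosenberg \& J. Spruck. {\em On complete mean
curvature $\frac12$ surfaces in $\mathbb H^2\times\R$}, Comm. Anal. Geom. 16,
989--1005, 2008.

\bibitem{HH} E. Hebey \& M. Herzlich. {\em Harmonic coordinates, harmonic radius
and convergence of Riemannian manifolds}, Rend. Mat. Appl. 17, 569--605, 1997.

\bibitem{HLW} H. Hong, H. Li \& G. Wang. {\em The stable Bernstein theorem in
$\R^7$}, arXiv:2609.15720.

\bibitem{Hoy} E. Hoy. {\em Zum Bernsteinschen Satz f\"ur Quasiminimalfl\"achen},
Z. Anal. Anwendungen 10, no. 4, 1991.

\bibitem{JXY} J. Jost, Y.L. Xin \& L. Yang. {\em The regularity of harmonic maps
into spheres and applications to Bernstein problems}, J. Differential Geom. 90,
131--176, 2012.

\bibitem{Maz} L. Mazet. {\em Stable minimal hypersurfaces in $\R^6$},
arXiv:2405.14662.

\bibitem{Mil} K. Miller. {\em Barriers on cones for uniformly elliptic operators},
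Ann. Mat. Pura Appl. 76, 93--105, 1967.

\bibitem{Nir} L. Nirenberg. {\em On nonlinear elliptic partial differential
equations and H\"older continuity}, Comm. Pure Appl. Math. 6, 103--156, 1953.

\bibitem{Oss} R. Osserman. {\em Proof of a conjecture of Nirenberg}, Comm. Pure
Appl. Math. 12, 229--232, 1959.

\bibitem{Pog} A. Pogorelov. {\em On the stability of minimal surfaces}, Soviet
Math. Dokl. 24, 274--276, 1981.

\bibitem{RST} H. Rosenberg, R. Souam \& E. Toubiana. {\em General curvature
estimates for stable $H$-surfaces in $3$-manifolds and applications},
J. Differential Geom. 84, 623--648, 2010.

\bibitem{Simon} L. Simon. {\em A H\"older estimate for quasiconformal maps between
surfaces in Euclidean space}, Acta Math. 139, 19--51, 1977.

\bibitem{Simons} J. Simons. {\em Minimal varieties in riemannian manifolds}, Ann.
of Math. 88, 62--105, 1968.

\bibitem{Sol} B. Solomon. {\em On the Gauss map of an area-minimizing
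hypersurface}, J. Differential Geom. 19, 221--232, 1984.

\bibitem{White} B. White. {\em A local regularity theorem for mean curvature
flow}, Ann. of Math. 161, 1487--1519, 2005.

\end{thebibliography}
\end{document}
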